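\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\pa{\partial}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\ls{\lesssim}
\def\jy{\langle y\rangle}
\def\jn{\langle\nu\rangle}
\def\ddt{\frac{d}{dt}}

\begin{document}

\title[Nonlinear Geostrophic Adjustment]{Nonlinear Geostrophic Adjustment in
the One Dimensional Inviscid Rotating Shallow Water System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Rotating Shallow Water system; geostrophic adjustment; quasilinear
Klein-Gordon equations; variable coefficients; global existence.}
\subjclass{35L72 (Primary) 35B40, 76U60 (Secondary)}

\begin{abstract}
We prove that classical solutions of the one dimensional inviscid Rotating
Shallow Water system exist for all time and converge to a geostrophic
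equilibrium, at the sharp rate $t^{-1/2}$, whenever the initial imbalance is
small, smooth and localized. The potential vorticity need not be uniform, and
the height may have large variation and different limits at the two ends of the
line. Global existence was previously known for constant potential vorticity.
Following an idea of Cheng and Xie, we use the transported invariant to turn the
system into a quasilinear Klein-Gordon equation. This equation now has variable
coefficients and a threshold resonance. We treat it with an adapted vector
field, normal forms, local decay and the conservation of energy.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

A rotating layer of fluid that is pushed out of geostrophic balance radiates
inertia-gravity waves. It is then expected to settle into a new balanced state,
selected by its potential vorticity. This process is called geostrophic
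adjustment. It was described by Rossby \cite{Rossby} and is a basic mechanism of
atmospheric and oceanic dynamics (\cite{Gill}).

Its classical setting is the Rotating Shallow Water (RSW) system for flows that
depend on one horizontal coordinate $x\in\R$,
\begin{align}
\label{RSWh}h_t+(hu)_x&=0,\\
\label{RSWu}u_t+uu_x+h_x-v&=0,\\
\label{RSWv}v_t+uv_x+u&=0,
\end{align}
with initial data $(h_0,u_0,v_0)$. Here $h>0$ is the height and $(u,v)$ is the
velocity. Gravity and the Coriolis parameter are normalized to one.

Every positive function $h_*(x)$ gives a steady state $(h_*,0,h_*')$, called a
geostrophic jet. The pair $(u_0,v_0-h_0')$ therefore measures the initial
imbalance. By (\ref{RSWv}), the quantity $x+v$ is constant along particle paths,
and so is the potential vorticity $(1+v_x)/h$. A jet is called an \emph{adjusted
state} of the data if it is obtained by moving the particles, $x\mapsto
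z=x+\zeta(x)$, while preserving mass and the first of these invariants:
\be\label{adjusted}
h_*(z)\,(1+\zeta'(x))=h_0(x),\qquad z+h_*'(z)=x+v_0(x).
\ee
Each particle then has the same potential vorticity in the jet as in the data.
The nonlinear adjustment problem is to show that the solution develops no shock
and converges to this jet.

Write $\langle x\rangle=(1+x^2)^{1/2}$ and, for integers $l,s\ge0$,
\[
\|g\|_{H^{l,s}}=\sum_{j\le l}\|\langle x\rangle^s\pa_x^jg\|_{L^2(\R)}.
\]

\begin{theorem}\label{mainTh}
Let $k\ge10^5$ be an integer and let $M\ge1$. There are positive constants
$\delta_0$ and $C$, depending only on $k$ and $M$, with the following property.
Suppose that
\[
M^{-1}\le h_0\le M,\qquad\|h_0'\|_{H^{k+12,10}}\le M,
\]
and
\[
\delta:=\|u_0\|_{H^{k+12,10}}+\|v_0-h_0'\|_{H^{k+12,10}}\le\delta_0.
\]
Then (\ref{RSWh})--(\ref{RSWv}) has a unique classical solution for all $t\ge0$.
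There is an adjusted state $(h_*,0,h_*')$, with
$\|\zeta\|_{H^{k+14,10}}\le C\delta$, such that
\be\label{conv}
\|(h-h_*,\,u,\,v-h_*')(t)\|_{W^{5,\infty}}\le C\delta(1+t)^{-1/2}.
\ee
The exponent $1/2$ cannot be improved unless $\delta=0$.
\end{theorem}

The theorem is deduced in Section \ref{sec:adjust} from Lemmas \ref{lemjet} and
\ref{lemKG} and Theorem \ref{KGTh}. It covers the following three situations.
\begin{itemize}
\item All small, smooth and localized perturbations of the rest state $(1,0,0)$
give global solutions, with no constraint on the potential vorticity.
\item Every smooth jet with localized velocity and height bounded away from zero
is stable under one dimensional perturbations, whatever its amplitude. The
perturbed flow converges to a nearby jet.
\item A smooth step of small height released from rest, such as
$h_0=1+\epsilon\tanh x$, adjusts without breaking.
\end{itemize}

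The linearized problem is classical, see \cite{Gill}. The nonlinear problem was
studied numerically by Kuo and Polvani \cite{KP}. Zeitlin, Medvedev and
Plougonven \cite{ZMP} studied it in Lagrangian variables, and discussed the
adjusted state, the absence of trapped waves and wave breaking. The closest
rigorous result is due to Cheng, Qu and Xie \cite{CQX}. They proved global
existence for small data with \emph{constant} potential vorticity, in which case
the final state is at rest. They also exhibited singularity formation for data
with small gradient and small energy, so that smallness of higher derivatives is
needed. To our knowledge, neither global existence for general small data nor
convergence to a nontrivial jet has been proved before.

Our starting point is the idea of Cheng and Xie \cite{CX} for the two dimensional
RSW system. They used the transported invariant to eliminate the non-dispersive
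mode, and obtained a quasilinear Klein-Gordon system to which vector fields
\cite{Klainerman} and normal forms \cite{Shatah,OTT} apply. Their reduction
requires uniform potential vorticity. In one dimension the invariant can be
frozen in the particle labels. The reduction is then available for all data, but
it leads to an equation with variable coefficients,
\[
\phi_{tt}+\phi=c(y)^{-1}\pa_y\big(c(y)F(y,\phi_y)\big).
\]

For quasilinear Klein-Gordon equations on the line with constant coefficients,
global existence under a null condition was proved by Delort \cite{Delort}. See
also Stingo \cite{Stingo}, the work of Guo, Han and Zhang \cite{GHZ} on the
Euler-Poisson system, and \cite{HIT} for recent lifespan bounds. The decay rate
$t^{-1/2}$ makes even cubic terms critical. Variable coefficients destroy the
Lorentz symmetry, and have been studied for semilinear equations in
\cite{LLS,GP,LLSS,LS}, among other works. A threshold resonance is a particular
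difficulty there, since it can slow down the decay \cite{LLS,LLSS}. Our equation
always has such a resonance, namely the inertial oscillation $\phi=\cos t$. We
are not aware of an earlier global result for a quasilinear equation in this
situation.

The proof rests on three observations.
\begin{itemize}
\item There is an explicit substitute $Z$ for the Lorentz boost of $\phi$. It
solves a Klein-Gordon equation whose operator has the two first order factors in
the opposite order. The only linear error is a localized multiple of $\phi_{ty}$.
Related factorizations are used in the study of kinks, see \cite{LS}.
\item The nonlinearity depends on $\phi$ only through $\phi_y$, which does not see
the resonance. We show that $\phi_y$ is locally integrable in time. This controls
the errors that the variable coefficients produce in the normal forms. Improved
local decay plays a similar role in \cite{LLS,LS}. The normal forms are used to
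correct the energy, as in \cite{HITW}.
\item The sharp decay follows from the conservation law for the physical energy,
averaged over thin cones. This replaces the asymptotic ordinary differential
equation of \cite{Delort,IT}, and no null condition has to be checked.
\end{itemize}

We have not tried to lower $k$, and we do not compute the phase of the radiated
waves. Nothing is claimed for perturbations that vary along the jet. Theorem
\ref{KGTh} is stated for a general flux $F$, so it is not tied to the shallow
water pressure law.

Section 2 constructs the adjusted state and derives the Klein-Gordon equation.
Section 3 contains the local theory and the vector field. Global existence for
the Klein-Gordon equation is proved in Section 4, and Theorem \ref{mainTh} in
Section 5. Three technical propositions are proved in the Appendix.

\section{Reformulation of the Problem}

Set $p(s)=\frac12\big(1-(1+s)^{-2}\big)=s+O(s^2)$. For functions $g>0$ and $\psi$
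with $1+\psi'>0$ we have
\be\label{pid}
\frac1{1+\psi'}\Big(\frac g{1+\psi'}\Big)'=g'-\frac1g\big(g^2p(\psi')\big)'.
\ee

\begin{lemma}\label{lemjet}
Under the assumptions of Theorem \ref{mainTh} there is a solution $(\zeta,h_*)$
of (\ref{adjusted}) with
\[
\|\zeta\|_{H^{k+14,10}}\le C\delta,\qquad C^{-1}\le h_*\le C,\qquad
\|h_*'\|_{H^{k+12,10}}\le C.
\]
\end{lemma}

\begin{proof}
Define $h_*$ by the first equation of (\ref{adjusted}). By (\ref{pid}), the second
equation becomes
\be\label{zeta}
\zeta-h_0^{-1}\big(h_0^2p(\zeta')\big)'=v_0-h_0'.
\ee
Let $\mathcal L\zeta=\zeta-h_0^{-1}(h_0^2\zeta')'$ and
$\omega=\langle\epsilon x\rangle^{10}$. Since $|\omega'|\le10\epsilon\omega$, the
form $\int h_0\omega^2\zeta\mathcal L\zeta\,dx$ is coercive on $H^{1,10}$ if
$\epsilon=\epsilon(M)$ is small. Apply the Lax-Milgram theorem, solve the equation
for $\zeta''$ and differentiate. This shows that $\mathcal L$ is an isomorphism
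from $H^{k+14,10}$ onto $H^{k+12,10}$, with bounds depending only on $k$ and $M$.
The contraction principle now solves (\ref{zeta}) for small $\delta$. The bounds
on $h_*$ follow from (\ref{adjusted}).
\end{proof}

Label each particle by its position $z$ in the adjusted state, and let
$\phi(t,z)$ be its displacement from that position. Introduce
\be\label{defy}
y=\int_0^zh_*^{-1/2}\,dz',\qquad c=h_*^{3/2},\qquad
F(y,w)=h_*^{1/2}p(h_*^{-1/2}w).
\ee

\begin{lemma}\label{lemKG}
Suppose that $|\phi_z|\le1/2$ and that $\phi$ is a smooth solution of
\be\label{KG}
\phi_{tt}+\phi=c^{-1}\pa_y\big(cF(y,\phi_y)\big)
\ee
with $\phi=-\zeta(x)$ and $\phi_t=u_0(x)$ at $t=0$, $z=x+\zeta(x)$. Then the
functions defined at the point $(t,z+\phi(t,z))$ by
\be\label{euler}
h=\frac{h_*(z)}{1+\phi_z},\qquad u=\phi_t,\qquad v=h_*'(z)-\phi
\ee
solve (\ref{RSWh})--(\ref{RSWv}) with data $(h_0,u_0,v_0)$.
\end{lemma}

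\begin{proof}
The curves $t\mapsto z+\phi(t,z)$ are the particle paths of $u$. Along them
$h(1+\phi_z)$ and $v+\phi$ are constant, which gives (\ref{RSWh}) and
(\ref{RSWv}). By (\ref{pid}), $h_x=h_*'-h_*^{-1}(h_*^2p(\phi_z))_z$. Hence
(\ref{RSWu}) reads
\[
\phi_{tt}+\phi=h_*^{-1}\big(h_*^2p(\phi_z)\big)_z,
\]
which is (\ref{KG}) by (\ref{defy}). The initial values are correct by
(\ref{adjusted}).
\end{proof}

After enlarging $M$, the coefficients (\ref{defy}) satisfy, for $|w|\le M^{-1}$
and $j+l\le k+10$,
\be\label{hyp}
\begin{gathered}
M^{-1}\le c\le M,\qquad F(y,0)=0,\qquad F_w(y,0)=1,\qquad|\pa_w^lF|\le M,\\
|\pa_y^jc|+|\pa_y^j\pa_w^lF|\le M\jy^{-10}\quad\text{if }j\ge1.
\end{gathered}
\ee
In Sections 3 and 4 and in the Appendix we use only (\ref{hyp}). Implicit
constants depend only on $k$ and $M$.

We write $\pa=(\pa_t,\pa_y)$, $\Box=\pa_t^2-\pa_y^2$, and
\[
\begin{gathered}
w=\phi_y,\qquad\mu=c'/c,\qquad D=\pa_y+\mu=c^{-1}\pa_yc,\\
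N=F(y,w)-w=b(y)w^2+O(w^3),\qquad m=N_w(y,w)=2bw+O(w^2).
\end{gathered}
\]
From now on, subscripts on $F$ and $N$ denote partial derivatives in the two
arguments, while $\pa_tN$ and $\pa_yN$ denote total derivatives. Equation
(\ref{KG}) gives
\be\label{flat}
(\Box+1)\phi=\mu w+DN,\qquad(\Box+1)w=\pa_y(\mu w+DN),
\ee
and the conservation law
\be\label{cons}
\pa_t(ce)=\pa_y(c\,\phi_tF),\qquad
e=\tfrac12(\phi_t^2+\phi^2)+\int_0^wF(y,s)\,ds.
\ee

\section{Local Wellposedness and the Vector Field}

It is convenient to move the initial time to $t=1$. In this section and the next,
\be\label{data}
\delta=\|\phi(1)\|_{H^{k+5,1}}+\|\phi_t(1)\|_{H^{k+4,1}}.
\ee

\begin{theorem}\label{localTh}
If $\delta$ is small, (\ref{KG}) has a unique solution on $[1,2]$. For
$|\alpha|\le k+5$, the functions $\jy\pa^\alpha\phi$ belong to $C([1,2],L^2)$ and
have norm at most $C\delta$. The solution extends with the same regularity as long
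as $\sum_{|\alpha|\le2}\|\pa^\alpha\phi\|_{L^\infty}$ stays below a small
constant.
\end{theorem}

\begin{proof}
The triple $(\phi,\phi_t,w)$ solves a symmetrizable hyperbolic system, so the
unweighted statement is the standard local theory \cite{Kato,Hormander}. The weight
is included by repeating the energy estimates with smooth bounded truncations of
$\jy$.
\end{proof}

This regularity justifies the computations below. Define
\be\label{defZ}
\lambda(y)=\frac1{c(y)}\int_0^yc,\qquad Z=tw+\lambda\phi_t.
\ee
Then $D\lambda=\lambda'+\mu\lambda=1$. The function
$y-\lambda=c^{-1}\int_0^ysc'(s)\,ds$ and its derivative are bounded. For constant
$c$, the quantity $Z$ is the Lorentz boost $t\phi_y+y\phi_t$.

\begin{lemma}\label{lemZ}
The function $Z$ satisfies
\be\label{eqZ}
Z_{tt}+Z-\pa_yDZ=\pa_y(mZ_y)-S+G,
\ee
where
\begin{align*}
S&=\pa_y(m\phi_t)+mw_t,\\
G&=2\mu\lambda(1+m)w_t+\pa_y(\mu\lambda m\phi_t)+t\,\pa_y(N_y+\mu N).
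\end{align*}
\end{lemma}

\begin{proof}
By (\ref{KG}) and $D\lambda=1$,
\begin{align*}
Z_{tt}+Z&=t\,\pa_yD(w+N)+2w_t+\lambda D(w_t+mw_t),\\
\pa_yDZ&=t\,\pa_yDw+(1+\lambda')w_t+\lambda w_{ty}.
\end{align*}
The difference is $2\mu\lambda w_t+t\,\pa_yDN+\lambda D(mw_t)$. Now use
\[
DN=mw_y+N_y+\mu N,\qquad
\lambda D(mw_t)=\pa_y(\lambda mw_t)+(2\mu\lambda-1)mw_t,
\]
together with $tw_y+\lambda w_t=Z_y-(1-\mu\lambda)\phi_t$.
\end{proof}

\section{Global Existence for the Klein-Gordon Equation}

We measure the solution at time $t$ by
\begin{align*}
A&=\sum_{|\alpha|\le6}\|\pa^\alpha\phi\|_{L^\infty},&
E&=\sum_{|\alpha|\le k+1}\|\pa^\alpha\phi\|_{L^2},\\
\Lambda&=\sum_{|\alpha|\le5}\|\jy^{-2}\pa^\alpha w\|_{L^\infty},&
Y&=\|Z\|_{H^1}+\|Z_t\|_{L^2}.
\end{align*}
Note that $\Lambda\le A\ls E$. Fix $\sigma=1/2000$, so that $12/(k-1)\le\sigma$.
For $T\ge2$ put
\[
\begin{gathered}
X=\sup_{1\le t\le T}\big\{t^{1/2}A+t^{-\sigma}(E+Y)\big\},\\
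X_0=\sup_{1\le t\le T}t^{-\sigma}E,\qquad X_1=X^{1-\sigma}X_0^\sigma.
\end{gathered}
\]
Thus $X_0\le X_1\le X$. The intermediate quantity $X_1$ will absorb the linear
error terms, whose coefficients are not small.

\begin{theorem}\label{KGTh}
Assume (\ref{hyp}) with $k\ge10^5$. There are positive constants $\delta_0$ and
$C$, depending only on $k$ and $M$, such that the solution of (\ref{KG}) is global
whenever the norm (\ref{data}) is at most $\delta_0$. Moreover,
\[
A(t)\le C\delta t^{-1/2},\qquad E(t)+Y(t)\le C\delta t^\sigma,\qquad
\int_1^\infty\Lambda\,dt\le C\delta.
\]
\end{theorem}

\begin{proof}
We use Lemmas \ref{lemlocal}, \ref{lemenergy} and \ref{lemdecay} below. Let $K$ be
a large constant, and let $\delta$ be small in terms of $K$. Suppose that
$X\le K\delta$ for some $T\ge2$. This holds for $T=2$ by Theorem \ref{localTh}.
Constants in this proof are independent of $K$.

Lemma \ref{lemlocal} gives
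\[
\int_1^t(A^2+\Lambda)\,ds\le K^2\delta^2\log t+CK\delta.
\]
For small $\delta$, the exponential factor in Lemma \ref{lemenergy} is therefore at
most $2t^\sigma$. That lemma yields $X_0\le C\delta$, and hence
$X_1\le CK^{1-\sigma}\delta$. Using Lemmas \ref{lemlocal} and \ref{lemenergy} once
more, we get $Y\le CK^{1-\sigma}\delta t^\sigma$. Lemma \ref{lemdecay} then gives
$A\le CK^{1-\sigma}\delta t^{-1/2}$.

Altogether $X\le CK^{1-\sigma}\delta$, which is at most $K\delta/2$ if $K$ is large.
By continuity and Theorem \ref{localTh}, the solution is global and $X\le K\delta$
for every $T$. The bound on $\int\Lambda$ follows from Lemma \ref{lemlocal}.
\end{proof}

In the three lemmas, $\phi$ is a solution on $[1,T]$ and $X$ is assumed to be
smaller than a constant depending only on $k$ and $M$. The first lemma says that,
on average, $w$ decays faster than $t^{-1}$ near the origin.

\begin{lemma}\label{lemlocal}
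We have $\int_1^T\Lambda\,dt\ls X_1$ and $\int_1^Tt\Lambda^2\,dt\ls X_1^2$.
\end{lemma}

\begin{proof}
The operator $-\pa_yD$ is self-adjoint on $L^2(c\,dy)$, with quadratic form
$\int c|D\psi|^2dy$. Let $\Omega=(1-\pa_yD)^{1/2}$. Then
$\|\Omega\psi\|_{L^2}\simeq\|\psi\|_{H^1}$, and by duality
$\|\Omega^{-1}\psi\|_{L^2}\ls\|\psi\|_{H^{-1}}$. The following linear estimate is
proved in the Appendix.

\begin{proposition}\label{proplinear}
For $R\ge1$,
\[
\int_0^R\|\jy^{-1}e^{\pm it\Omega}\psi\|_{L^2}^2\,dt\ls R^{1/2}\|\psi\|_{L^2}^2.
\]
\end{proposition}

Since $tw=Z-\lambda\phi_t$, we have
\[
\|t(N_y+\mu N)\|_{L^2}\ls\|w\|_{L^\infty}\|\jy^{-1}tw\|_{L^2}\ls A(Y+E).
\]
Hence the right side of (\ref{eqZ}) has $H^{-1}$ norm at most
$CA(1+Y+E)\ls Xt^{-1/2+\sigma}$.

Let $2\le\tau\le T$. Divide $[\tau/2,\tau]$ into $O(\tau^{1/2})$ intervals $I$ of
length at most $R=\tau^{1/2}$. On each of them, Duhamel's formula, Minkowski's
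inequality and Proposition \ref{proplinear} give
\[
\|\jy^{-1}Z\|_{L^2(I\times\R)}\ls R^{1/4}\big(X\tau^\sigma+RX\tau^{-1/2+\sigma}\big)
\ls X\tau^{1/8+\sigma}.
\]
Square and sum over $I$. On the strip $\Sigma=[\tau/2,\tau]\times\R$ we obtain
$\|\jy^{-1}Z\|_{L^2(\Sigma)}\ls X\tau^{3/8+\sigma}$. Also
$\|\jy^{-2}\lambda\phi_t\|_{L^2(\Sigma)}\ls X$. Therefore $g=\jy^{-2}w$ satisfies
\[
\|g\|_{L^2(\Sigma)}\ls X\tau^{-5/8+\sigma},\qquad
\|g\|_{H^k(\Sigma)}\ls X_0\tau^{1/2+\sigma}.
\]
The strip has width at least one, so Sobolev interpolation holds on it with a
uniform constant. Since $6/k\le\sigma$,
\[
\|\Lambda\|_{L^2(\tau/2,\tau)}\ls\|g\|_{H^6(\Sigma)}
\ls\|g\|_{L^2(\Sigma)}^{1-\sigma}\|g\|_{H^k(\Sigma)}^\sigma\ls X_1\tau^{-9/16}.
\]
Thus $\int_{\tau/2}^\tau\Lambda\ls X_1\tau^{-1/16}$ and
$\int_{\tau/2}^\tau t\Lambda^2\ls X_1^2\tau^{-1/8}$. Sum over dyadic $\tau$, and use
$\Lambda\ls X_0$ on $[1,2]$.
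\end{proof}

The energy estimates require some terminology. A \emph{monomial} of degree $d\ge1$
is a product
\[
a(y,w)\,\pa^{\alpha_1}w\cdots\pa^{\alpha_d}w
\]
with a bounded coefficient $a$ built from $c$ and $F$. Its \emph{order} is
$\sum|\alpha_i|$. It is \emph{localized} if $|a|\ls\jy^{-10}$. By (\ref{hyp}), a
$y$-derivative falling on the explicit $y$-dependence of a coefficient produces a
localized one.

The symbol $[f_1,f_2,f_3]$ denotes any form
\[
\int_{\R^2}\int_\R f_1(y-y_1)f_2(y-y_2)f_3(y)\,dy\,d\varpi(y_1,y_2),
\]
where $\varpi$ is a fixed signed measure whose total variation has finite moments
of all orders. An example is $\int f_1f_2f_3\,dy$. The class is invariant under
permutations of the arguments. These forms obey H\"older's inequality, and in
estimating them a power of $\jy$ may be moved from one argument to another. We write
$\pa^{\le j}$ for any derivative of order at most $j$. The next two propositions are
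proved in the Appendix.

\begin{proposition}\label{propprod}
(i) A monomial of degree at least two and order at most $k$ has $L^2$ norm $O(AE)$.

(ii) Let $P_1,P_2,P_3$ be monomials of total degree $d$ and total order at most
$2k+5$, in which every factor has order at most $k$. Then
\[
|[P_1,P_2,P_3]|\ls A^{d-2}E^2.
\]
If $d=3$ and one of the monomials is localized, then $|[P_1,P_2,P_3]|\ls\Lambda E^2$.
\end{proposition}

\begin{proposition}\label{propNF}
Let the functions below be smooth, with square integrable derivatives in $y$.

(i) We have $\int f_1f_2f_3\,dy=\ddt\mathcal C+\mathcal R$. Here $\mathcal C$ is a
finite sum of forms $[\pa^{\le1}f_1,\pa^{\le1}f_2,\pa^{\le1}f_3]$, and $\mathcal R$
is a finite sum of forms
\[
[(\Box+1)f_i,\pa^{\le1}f_j,\pa^{\le1}f_l],\qquad\{i,j,l\}=\{1,2,3\}.
\]
In the latter forms, a term $\pa_yg$ of $(\Box+1)f_i$ may be replaced by $g$, at
the cost of changing the measure.

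(ii) Put $r=(\Box+1)g-mg_{yy}$. Each of $\int fg_t^2\,dy$ and $\int fg_y^2\,dy$
equals $\ddt\mathcal C+\mathcal R$. Here $\mathcal C$ is a finite sum of forms
$[\pa^{\le3}f,\pa^{\le1}g,\pa^{\le1}g]$ and $[\pa^{\le1}f,mg_y,g_y]$, and
$\mathcal R$ is a finite sum of forms
\[
\begin{gathered}
{}[\pa^{\le2}(\Box+1)f,\pa^{\le1}g,\pa^{\le1}g],\qquad[\pa^{\le3}f,r,\pa^{\le1}g],\\
{}[\pa^{\le3}f,(\pa^{\le1}m)\pa^{\le1}g,\pa^{\le1}g].
\end{gathered}
\]
\end{proposition}

Apart from $r$, at most one derivative of $g$ appears in (ii). This is why the
quasilinear term causes no loss of derivatives.

\begin{lemma}\label{lemenergy}
Let $\mathcal G(t)=\exp\big(C\int_1^t(A^2+\Lambda)\,ds\big)$, with $C$ large. Then
\[
E(t)\ls\delta\,\mathcal G(t),\qquad
Y(t)\ls\Big(\delta+\int_1^t(\Lambda+s\Lambda^2)\,ds\Big)\mathcal G(t).
\]
\end{lemma}

\begin{proof}
\emph{Step 1. Time derivatives control $E$.} Define
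\[
\mathcal E_0=\frac12\sum_{j=0}^k\int c\,\big((\pa_t^{j+1}\phi)^2+(\pa_t^j\phi)^2
+(\pa_t^jw)^2\big)\,dy.
\]
This controls the derivatives in $E$ that contain $\pa_y$ at most once. For
$|\alpha|\le k-1$, (\ref{flat}) gives
\[
\pa^\alpha\phi_{yy}=\pa^\alpha(\phi_{tt}+\phi-\mu w)-\pa^\alpha DN.
\]
The last term is $O(AE)$ in $L^2$ by Proposition \ref{propprod}(i). The other terms
have fewer $y$-derivatives than the left side. By induction on the number of
$y$-derivatives, $E\ls\mathcal E_0^{1/2}+AE$. Since $A$ is small,
$\mathcal E_0\simeq E^2$.

\emph{Step 2. The estimate for $E$.} Differentiate (\ref{KG}) $j$ times in $t$ and
test with $c\,\pa_t^{j+1}\phi$. The linear terms cancel exactly, and
\be\label{dE0}
\ddt\mathcal E_0=-\sum_{j=0}^k\int c\,\pa_t^{j+1}w\,\pa_t^jN\,dy.
\ee
Call a term \emph{negligible} if it has the form
$\ddt O(AE^2)+O((A^2+\Lambda)E^2)$. We show that (\ref{dE0}) is negligible.

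The part $N-bw^2$ produces monomials of degree at least four and order at most
$2k+1$. Only the factor $\pa_t^{k+1}w$ can have order above $k$. Remove it by one
integration by parts in $t$. If a factor $\pa_t^kw$ is also present, first write
$\pa_t^{k+1}w\,\pa_t^kw=\frac12\pa_t(\pa_t^kw)^2$. By Proposition
\ref{propprod}(ii), the result is negligible.

The part $bw^2$ produces terms
\[
\int cb\,\pa_t^{j_1}w\,\pa_t^{j_2}w\,\pa_t^{j_3}w\,dy,\qquad j_1\ge j_2\ge j_3,
\]
where $j_1\le k+1$ and $j_1+j_2+j_3$ is odd and at most $2k+1$. If $j_1\ge j_2+2$,
an integration by parts in $t$ lowers the largest order. If $j_1=j_2+1$ and
$j_3<j_2$, write the first two factors as $\frac12\pa_t(\pa_t^{j_2}w)^2$ and
integrate by parts. If $j_1=j_2+1$ and $j_3=j_2$, the term is a time derivative. All
boundary terms are $O(AE^2)$. So it suffices to consider
\[
\int fg_t^2\,dy,\qquad f=cb\,\pa_t^iw,\qquad g=\pa_t^{l-1}w,
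\]
with $1\le i\le l\le k$ and $i+2l\le2k+1$. Note that $i+4\le k$.

Apply Proposition \ref{propNF}(ii). By (\ref{flat}), $(\Box+1)f$ is a sum of
monomials of order at most $i+2$. Similarly,
\[
r=\pa_t^{l-1}\pa_y(\mu w+DN)-m\,\pa_t^{l-1}w_{yy}
\]
is a sum of monomials of order at most $l+1$. Every factor in $r$ has order at most
$l$, because the only term with a factor of order $l+1$ has been subtracted. In both
$(\Box+1)f$ and $r$, the monomials of degree one are localized.

Consequently every form in $\mathcal C$ and $\mathcal R$ has total order at most
$i+2l+4\le2k+5$, with all factors of order at most $k$. Every form in $\mathcal R$
either has degree at least four or contains a localized monomial. By Proposition
\ref{propprod}(ii), $\int fg_t^2\,dy$ is negligible.

We have found $\mathcal E=\mathcal E_0+O(AE^2)\simeq E^2$ such that
\be\label{dE}
\Big|\ddt\mathcal E\Big|\ls(A^2+\Lambda)E^2.
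\ee
Gronwall's inequality gives the bound on $E$.

\emph{Step 3. The estimate for $Y$.} Let $W=E+Y$ and $\gamma=\Lambda+t\Lambda^2$.
From Lemma \ref{lemZ},
\[
\|S\|_{L^2}\ls AE,\qquad\|G\|_{L^2}\ls\gamma.
\]
In this step, negligible means $\ddt O(AW^2)+O((A^2+\Lambda)W^2+\gamma W)$. Put
\[
\mathcal Y_0=\frac12\int c\,\big(Z_t^2+Z^2+(DZ)^2+mZ_y^2\big)\,dy\simeq Y^2.
\]
By (\ref{eqZ}),
\[
\ddt\mathcal Y_0=\int\Big(\frac c2\,\pa_tm\,Z_y^2-c'mZ_yZ_t-cSZ_t+cGZ_t\Big)dy.
\]
The second and fourth terms are negligible. Moreover $\pa_tm=2bw_t+O(A^2)$, and
$S$ differs from
\[
S_2=2b(w_y\phi_t+2ww_t)
\]
by $O((A^2+\Lambda)E)$ in $L^2$. It remains to treat
\[
I_1=\int cb\,w_tZ_y^2\,dy,\qquad I_2=\int cS_2Z_t\,dy.
\]
We use two consequences of (\ref{flat}) and (\ref{eqZ}):
\begin{gather}
\label{coef}\|\pa^\beta(\Box+1)(cb\,\pa^\alpha w)\|_{L^\infty}\ls A^2+\Lambda
\quad\text{for }|\alpha|+|\beta|\le3,\\
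\label{flatZ}(\Box+1)Z=\pa_y(\mu Z)+\pa_y(mZ_y)-S+G.
\end{gather}

For $I_1$, apply Proposition \ref{propNF}(ii) with $f=cb\,w_t$ and $g=Z$, placing
the first argument of each form in $L^\infty$. Then $\mathcal C=O(AY^2)$. The first
and third types of remainder are $O((A^2+\Lambda)Y^2)$, by (\ref{coef}) and
$\pa^{\le1}m=O(A)$. In the second type,
\[
r=\pa_y(\mu Z)+\pa_ym\,Z_y-S+G.
\]
For the term $\pa_y(\mu Z)$, move a weight $\jy^{-2}$ onto $\pa^{\le3}f$, which
gives $O(\Lambda Y^2)$. The other terms give $O(A^2W^2+\gamma W)$. Thus $I_1$ is
negligible.

Integrate $I_2$ by parts in $t$. The boundary term is $O(AEY)$, and we are left with
terms $\int f_1f_2Z\,dy$, where
\[
f_1=cb\,\pa^\alpha w,\qquad f_2=\pa^\beta\phi,\qquad|\alpha|,|\beta|\le2.
\]
Apply Proposition \ref{propNF}(i), with $f_1$ in $L^\infty$ and the other two
arguments in $L^2$. Then $\mathcal C=O(AEY)$. The remainders with $(\Box+1)f_1$ are
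controlled by (\ref{coef}). Those with $(\Box+1)f_2$ are controlled by
$\|(\Box+1)f_2\|_{L^2}\ls\Lambda+AE$. In those with $(\Box+1)Z$, use (\ref{flatZ}),
replace $\pa_y(mZ_y)$ by $mZ_y$, and treat the other terms as for $I_1$. Thus $I_2$
is negligible too.

Adding (\ref{dE}), we obtain $\mathcal W=\mathcal E+\mathcal Y_0+O(AW^2)\simeq W^2$
with
\[
\Big|\ddt\mathcal W\Big|\ls(A^2+\Lambda)\mathcal W+\gamma\,\mathcal W^{1/2}.
\]
Since $W(1)\ls\delta$, Gronwall's inequality completes the proof.
\end{proof}

The last lemma recovers the exact rate $t^{-1/2}$, although $E$ and $Y$ may grow.

\begin{lemma}\label{lemdecay}
Let $\delta_1=X_1+\sup_{1\le t\le T}t^{-\sigma}Y$. Then $A(t)\ls\delta_1t^{-1/2}$ on
$[1,T]$.
\end{lemma}

\begin{proof}
For $t\le2$ this follows from $A\ls E$, so let $t\ge2$. Put
\[
\eta=2\sigma=10^{-3},\qquad\nu=y/t,\qquad\kappa=1-\nu^2,\qquad\Theta=w+\nu\phi_t.
\]

\emph{Step 1. Pointwise relations.} Since $t\Theta=Z+(y-\lambda)\phi_t$,
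\be\label{Theta}
\|\Theta\|_{H^1}+\|\Theta_t\|_{L^2}\ls\delta_1t^{-1+\sigma}.
\ee
On the strip $[t-1,t]\times\R$ we have the interpolation inequality
$\|g\|_{C^{12}}\ls\|g\|_{C^0}^{1-\sigma}\|g\|_{C^{k-1}}^\sigma$. Apply it to $\phi$
and to $\jn^{-1}\Theta$. Both have $C^{k-1}$ norm $O(X_0t^\sigma)$, so for
$|\alpha|\le12$,
\be\label{crude}
|\pa^\alpha\phi|\ls\delta_1t^{-1/2+\eta},\qquad
|\pa^\alpha\Theta|\ls\jn\delta_1t^{-1+\eta}.
\ee
As $w=\Theta-\nu\phi_t$, it follows that
\be\label{wloc}
|\pa^\alpha w|\ls\jy\delta_1t^{-1+\eta},\qquad|\alpha|\le11.
\ee
Let $\psi=\pa^\alpha\phi$. Derivatives of $\nu$ are $O(\jn/t)$. Hence
(\ref{crude}), (\ref{wloc}) and (\ref{flat}) give
\begin{align}
\label{rel1}\psi_y+\nu\psi_t&=O(\jn\delta_1t^{-1+\eta}),&&|\alpha|\le11,\\
\label{rel2}(\Box+1)\psi&=O(\delta_1t^{-1+2\eta}),&&|\alpha|\le10.
\end{align}
Using (\ref{rel1}) twice, $\psi_{yy}=\nu^2\psi_{tt}+O(\jn^2\delta_1t^{-1+\eta})$.
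Combined with (\ref{rel2}), this yields
\be\label{rel3}
|\kappa\psi_{tt}+\psi|+|\kappa\psi_{yy}+\nu^2\psi|\ls\jn^2\delta_1t^{-1+2\eta},
\qquad|\alpha|\le10.
\ee

\emph{Step 2. The region $|y|\ge t$.} Here $\kappa\le0$. The function $\psi$ tends
to zero at infinity, so $|\psi|$ attains its maximum over this region. At an
interior maximum point $\psi\psi_{yy}\le0$, and at a boundary point $\kappa=0$. In
both cases $\kappa\psi\psi_{yy}\ge0$. By (\ref{rel3}),
\be\label{ext}
|\pa^\alpha\phi|\ls\delta_1t^{-1+2\eta}\qquad\text{for }|y|\ge t,\quad|\alpha|\le10.
\ee

\emph{Step 3. A slowly varying density.} Define
\[
n=\tfrac12(\phi^2+\phi_t^2)-\int_0^wsF_w(y,s)\,ds,\qquad
\Gamma(t,\nu)=t\,n(t,\nu t).
\]
By (\ref{KG}), $\phi=-\phi_{tt}+F_ww_y+F_y+\mu F$. Therefore
\begin{align*}
\pa_yn&=\phi_tw_t-w\phi_{tt}+O(\jy^{-10}w^2)\\
&=\phi_t\Theta_t-\phi_{tt}\Theta+\nu t^{-1}\phi_t^2+O(\jy^{-10}w^2).
\end{align*}
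By (\ref{Theta})--(\ref{wloc}), the norm of $\pa_yn$ in $L^2(|y|\le2t)$ is
$O(\delta_1^2t^{-3/2+2\eta})$. Thus, for $|\nu|,|\nu'|\le2$,
\be\label{holder}
|\Gamma(t,\nu)|\ls\delta_1^2t^{2\eta},\qquad
|\Gamma(t,\nu)-\Gamma(t,\nu')|\ls\delta_1^2t^{2\eta}|\nu-\nu'|^{1/2}.
\ee

\emph{Step 4. The density is almost constant along rays.} Let
$\ell=\kappa\phi_t^2-\phi^2$. In the region $|\nu|\le2$, write $\approx$ for
equality up to $O(\delta_1^2t^{-3/2+3\eta})$. Cubic terms have this size. By
(\ref{rel1}) and (\ref{rel3}), in quadratic terms we may replace $w$ by
$-\nu\phi_t$, $w_t$ by $-\nu\phi_{tt}$, and $\kappa\phi_{tt}$ by $-\phi$. This gives
\be\label{napp}
n\approx\tfrac12(\phi^2+\kappa\phi_t^2),\qquad
e\approx\tfrac12\big(\phi^2+(1+\nu^2)\phi_t^2\big),
\ee
and then
\be\label{alg}
\phi_tF+\nu e\approx-\tfrac12\nu\ell,\qquad
\kappa e\approx n+\tfrac12\nu^2\ell,\qquad
\nu\ell\approx-\kappa\,\pa_y(\phi\phi_t).
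\ee
Let $\chi\in C_c^2(-2,2)$. Use the last relation in (\ref{alg}) and integrate by
parts. Since $c'\in L^1$,
\be\label{osc}
\Big|\int c\,\chi(\nu)\,\nu\ell\,dy\Big|\ls\|\chi\|_{C^1}\delta_1^2t^{-1/2+3\eta}.
\ee
Now set $J(t)=\int c\,e\,\kappa\chi(\nu)\,dy$. The conservation law (\ref{cons})
gives
\[
J'(t)=-\frac1t\int c\,\frac{d(\kappa\chi)}{d\nu}\,(\phi_tF+\nu e)\,dy.
\]
From (\ref{alg}) and (\ref{osc}) we conclude that
\be\label{J}
t|J'(t)|+\Big|J(t)-\int c(\nu t)\Gamma(t,\nu)\chi(\nu)\,d\nu\Big|
\ls\|\chi\|_{C^2}\delta_1^2t^{-1/2+3\eta}.
\ee

Fix $0\le\nu_0\le1$ and $2\le\tau\le T$, and let $\epsilon=\frac14\tau^{-1/7}$.
Choose $\chi\ge0$ supported in $[\nu_0+\epsilon,\nu_0+2\epsilon]$, with $\int\chi=1$
and $\|\chi\|_{C^2}\ls\epsilon^{-3}$. Let $\tau\le t\le\min\{2\tau,T\}$. On the
support of $\chi$ we have $c(\nu t)=c(+\infty)+O((\epsilon\tau)^{-1})$. By
(\ref{holder}) and (\ref{J}), both $J(t)-J(\tau)$ and
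$J(t)-c(+\infty)\Gamma(t,\nu_0)$ are
\[
O\big(\delta_1^2\tau^{3\eta}(\epsilon^{1/2}+\epsilon^{-3}\tau^{-1/2}
+(\epsilon\tau)^{-1})\big)=O(\delta_1^2\tau^{-1/15}).
\]
The case $-1\le\nu_0<0$ is symmetric, with $c(-\infty)$. Summing over dyadic time
intervals, we obtain
\be\label{ray}
|\Gamma(t,\nu)-\Gamma(\tau,\nu)|\ls\delta_1^2\tau^{-1/15}\qquad
\text{for }2\le\tau\le t\le T,\quad|\nu|\le1.
\ee

\emph{Step 5. The region $|y|<t$.} Here $0<\kappa\le1$. Let $j\le8$, and put
$\tau=2\kappa^{-120}$.

If $t\le\tau$, then $\kappa\ls t^{-1/120}$. By (\ref{rel3}) and (\ref{crude}),
\[
|\pa_t^j\phi|\ls\kappa|\pa_t^{j+2}\phi|+\delta_1t^{-1+2\eta}\ls\delta_1t^{-1/2}.
\]

Suppose that $t\ge\tau$. At the point $(\tau,\nu\tau)$, five applications of
(\ref{rel3}) give
\[
|\phi|+|\phi_t|\ls\delta_1\big(\kappa^5\tau^{-1/2+\eta}+\tau^{-1+2\eta}\big).
\]
By (\ref{napp}), $|\Gamma(\tau,\nu)|\ls\delta_1^2(\kappa^{10}\tau^{2\eta}
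+\tau^{-1/2+3\eta})\ls\delta_1^2\kappa^8$. By (\ref{ray}), also
$|\Gamma(t,\nu)|\ls\delta_1^2\kappa^8$. Returning to (\ref{napp}) at time $t$, we find
\[
\phi^2+\kappa\phi_t^2\ls\delta_1^2\kappa^8t^{-1}.
\]
Now use (\ref{rel3}) to express $\pa_t^j\phi$ through $\phi$ or $\phi_t$. Since
$\kappa^{-4}\le t^{1/30}$,
\[
|\pa_t^j\phi|\ls\kappa^{-j/2}(\phi^2+\kappa\phi_t^2)^{1/2}
+\kappa^{-4}\delta_1t^{-1+2\eta}\ls\delta_1t^{-1/2}.
\]

Together with (\ref{ext}), this proves
$\|\pa_t^j\phi\|_{L^\infty}\ls\delta_1t^{-1/2}$ for $j\le8$. By (\ref{rel2}), the
same bound holds for $\pa_y^{2i}\pa_t^j\phi$ when $2i+j\le8$. The remaining
derivatives in $A$ are controlled by
$\|g_y\|_{L^\infty}\ls\|g\|_{L^\infty}+\|g_{yy}\|_{L^\infty}$.
\end{proof}

\section{Convergence to the Adjusted State}\label{sec:adjust}

We now prove Theorem \ref{mainTh}. Let $\zeta$ and $h_*$ be given by Lemma
\ref{lemjet}. The maps $x\mapsto z\mapsto y$ are diffeomorphisms. Their derivatives
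and those of their inverses are bounded up to order $k+10$, and
$\langle x\rangle\simeq\langle z\rangle\simeq\jy$. Hence the data in Lemma
\ref{lemKG} have size $O(\delta)$ in $H^{k+5,1}\times H^{k+4,1}$.

Theorem \ref{KGTh}, shifted back in time, provides a global solution $\phi$ with
\[
\sum_{|\alpha|\le6}\|\pa^\alpha\phi(t)\|_{L^\infty}\le C\delta(1+t)^{-1/2}.
\]
In particular $|\phi_z|\le1/2$, and (\ref{euler}) defines a global classical solution
of the RSW system. It is unique because the system is symmetrizable hyperbolic for
$h>0$. At the point $x=z+\phi(t,z)$,
\be\label{diff}
\begin{aligned}
h-h_*(x)&=-\frac{h_*(z)\phi_z}{1+\phi_z}+h_*(z)-h_*(z+\phi),\\
u&=\phi_t,\\
v-h_*'(x)&=-\phi+h_*'(z)-h_*'(z+\phi).
\end{aligned}
\ee
Differentiating up to five times with $\pa_x=(1+\phi_z)^{-1}\pa_z$ gives
(\ref{conv}).

It remains to show that the rate is sharp. If $\delta>0$, then $\phi$ is not
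identically zero, and the conserved energy $\mathcal I=\int ce\,dy$ is positive. Since
$|\phi_tF|\ls e$, the law (\ref{cons}) gives $\ddt\int\jy ce\,dy\ls\mathcal I$. So for
large $t$, at least half of the energy lies in $|y|\le Ct$. The energy in a fixed
interval $|y|\le R$ tends to zero. Therefore
\[
\sup_{|y|\ge R}e(t,y)\gtrsim\mathcal I/t\qquad\text{for large }t.
\]
If $R$ is large, then $h_*'$ and $h_*''$ are small in $|y|\ge R$. There (\ref{diff})
shows that $|h-h_*|+|u|+|v-h_*'|\gtrsim e^{1/2}$. The left side of (\ref{conv}) is
thus bounded below by a positive multiple of $t^{-1/2}$ for large $t$. \qed

\section{Appendix: Proofs of Propositions \ref{proplinear}--\ref{propNF}}

\begin{proof}[Proof of Proposition \ref{proplinear}]
The Gronwall argument in $y$ below is in the spirit of Burq and Planchon \cite{BP}.
Norms without a subscript are those of $L^2(c\,dy)$.

\emph{Step 1.} Suppose that the spectral support of $\psi$ with respect to $\Omega$
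lies in $[\omega,\omega+1/R]$, where $\omega\ge1$. We claim that
\be\label{window}
\|\psi\|_{L^\infty}^2\ls R^{-1/2}\|\psi\|^2.
\ee
Put $s=(\omega^2-1)^{1/2}$ and $\rho=-\pa_yD\psi-s^2\psi$. The spectral theorem gives
\[
\|\rho\|\le3\omega R^{-1}\|\psi\|,\qquad
\|D\psi\|^2\le(s^2+3\omega R^{-1})\|\psi\|^2.
\]
If $s^2\le1/R$, then $\|D\psi\|\ls R^{-1/2}\|\psi\|$. Since $(c\psi)_y=cD\psi$, we have
$\|\psi\|_{L^\infty}^2\ls\|\psi\|\|D\psi\|$, and (\ref{window}) follows.

If $s^2\ge1/R$, then $\omega/R\ls s^2$, so $\|D\psi\|\ls s\|\psi\|$. The function
$Q=s^2|\psi|^2+|D\psi|^2$ vanishes at infinity and satisfies
\[
Q'=-2\mu s^2|\psi|^2-2\operatorname{Re}\big(\rho\,\overline{D\psi}\big).
\]
As $\mu\in L^1$, Gronwall's inequality gives
$\sup Q\ls\|\rho\|\|D\psi\|\ls s\omega R^{-1}\|\psi\|^2$. Divide by $s^2$ and use
$\omega/s\le2R^{1/2}$ to obtain (\ref{window}).

\emph{Step 2.} Write a general $\psi$ as $\sum_{j\ge0}\psi_j$, where $\psi_j$ has
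spectral support in $[1+j/R,1+(j+1)/R)$. Choose a Schwartz function $\beta$ with
$|\beta|\ge1$ on $[0,1]$ and with $\hat\beta$ compactly supported. The Fourier
transforms in $t$ of $\beta(t/R)e^{\pm it\Omega}\psi_j$ have boundedly overlapping
supports. By Plancherel's theorem, $\jy^{-1}\in L^2$ and (\ref{window}),
\begin{align*}
\int_0^R\|\jy^{-1}e^{\pm it\Omega}\psi\|^2dt
&\ls\sum_j\int_\R|\beta(t/R)|^2\|e^{\pm it\Omega}\psi_j\|_{L^\infty}^2\,dt\\
&\ls R^{1/2}\sum_j\|\psi_j\|^2=R^{1/2}\|\psi\|^2.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{propprod}]
Put $\theta(\alpha)=\max\{|\alpha|-5,0\}/(k-5)$. We first show that, for
$|\alpha|\le k$ and $\theta(\alpha)\le\theta\le1$,
\be\label{GN}
\|\pa^\alpha w\|_{L^{2/\theta}}\ls A^{1-\theta}E^\theta,\qquad
\|\jy^{-2}\pa^\alpha w\|_{L^{2/\theta}}\ls\Lambda^{1-\theta}E^\theta.
\ee

Suppose that $\pa^\alpha$ contains at most one time derivative. Use the
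Gagliardo-Nirenberg inequality
\[
\|\pa_y^jg\|_{L^{2l/j}}\ls\|g\|_{L^\infty}^{1-j/l}\|\pa_y^lg\|_{L^2}^{j/l},
\qquad0\le j\le l=k-5,
\]
with $g=\pa_y^5w$ or $g=\pa_y^4w_t$. This gives the first bound for
$\theta=\theta(\alpha)$. Larger $\theta$ follow by interpolation with $L^2$. The same
argument for $\jy^{-2}w$ gives the second bound.

For general $\alpha$, use (\ref{flat}) repeatedly to eliminate $w_{tt}$. This writes
$\pa^\alpha w$ as a sum of monomials of order at most $|\alpha|$, whose factors
$\pa^{\beta_i}w$ contain at most one time derivative. Since
$\sum\theta(\beta_i)\le\theta(\alpha)$, we can choose $\theta_i\ge\theta(\beta_i)$
with $\sum\theta_i=\theta$. H\"older's inequality and $\Lambda\le A\le1$ give
(\ref{GN}). For the second bound, the weight is put on any one factor.

Part (i) follows from (\ref{GN}) with exponents $\theta_i$ whose sum is one.

For (ii), let $\pa^{\alpha_i}w$ be all the factors. Then $\sum\theta(\alpha_i)\le2$.
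Indeed, this is clear if at most two of them have $|\alpha_i|>5$. Otherwise the sum is
at most $(2k+5-15)/(k-5)=2$. Choose $\theta_i\in[\theta(\alpha_i),1]$ with
$\sum\theta_i=2$, and apply H\"older's inequality and (\ref{GN}). In the localized
case, first give a weight $\jy^{-2}$ to each of the three factors.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propNF}]
\emph{Step 1.} Part (i) is a symmetric version of Shatah's normal form
\cite{Shatah,OTT}. On the plane $\xi_1+\xi_2+\xi_3=0$ let
\[
\Delta=3+2(\xi_1^2+\xi_2^2+\xi_3^2)=3+4(\xi_1^2+\xi_1\xi_2+\xi_2^2),
\]
and define the symmetric form
\[
\langle f_1,f_2,f_3\rangle=\frac1{(2\pi)^2}\int
\frac{\hat f_1(\xi_1)\hat f_2(\xi_2)\hat f_3(\xi_3)}\Delta\,d\xi_1d\xi_2.
\]
Up to a linear change of variables, its kernel is the Bessel potential of order two
on $\R^2$. This kernel and its gradient are integrable against any polynomial weight.
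So $\langle f_1,f_2,f_3\rangle$ and $\langle\pa_yf_1,f_2,f_3\rangle$ are both forms of
the type $[f_1,f_2,f_3]$. With sums over cyclic permutations, let
\[
\mathcal T=2\langle\pa_tf_1,\pa_tf_2,\pa_tf_3\rangle+\sum_{\rm cyc}
\big(\langle\pa_tf_1,f_2,f_3\rangle+2\langle\pa_tf_1,\pa_yf_2,\pa_yf_3\rangle\big).
\]
Put $R_i=(\Box+1)f_i$, so that $\pa_t^2\hat f_i=-(1+\xi_i^2)\hat f_i+\hat R_i$. In
$\ddt\mathcal T$, the coefficient of $\hat f_1\hat f_2\hat f_3/\Delta$ is
\[
-\sum_{\rm cyc}(1+\xi_1^2)(1-2\xi_2\xi_3)=-\Delta.
\]
The coefficient of $\hat f_1\,\pa_t\hat f_2\,\pa_t\hat f_3/\Delta$ is
\[
(1-2\xi_1\xi_3)+(1-2\xi_1\xi_2)-2(1+\xi_1^2)=0,
\]
and likewise for its permutations. Hence
\begin{multline*}
\int f_1f_2f_3\,dy=-\ddt\mathcal T+\sum_{\rm cyc}\big(\langle R_1,f_2,f_3\rangle\\
+2\langle R_1,\pa_yf_2,\pa_yf_3\rangle+2\langle R_1,\pa_tf_2,\pa_tf_3\rangle\big).
\end{multline*}
This proves (i).

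\emph{Step 2.} Write $\equiv$ for equality modulo terms $\ddt\mathcal C+\mathcal R$ of
the kinds allowed in (ii). Let $\pa_\pm=\pa_t\pm\pa_y$, so that $\Box=\pa_+\pa_-$.
Insert $f=(\Box+1)f-\pa_\mp\pa_\pm f$ and integrate by parts:
\[
\int f(\pa_\pm g)^2dy\equiv2\int\pa_\pm f\,\pa_\pm g\,\Box g\,dy
=2\int\pa_\pm f\,\pa_\pm g\,(-g+mg_{yy}+r)\,dy.
\]
The term with $r$ is allowed. In the term with $m$, use
\[
2g_{yy}\pa_\pm g=\pa_y(2g_yg_t\pm g_y^2)-\pa_t(g_y^2)
\]
and move these derivatives onto $m\,\pa_\pm f$. The result is allowed as well. One more
integration by parts in the remaining term gives
\be\label{null1}
\int f(\pa_\pm g)^2dy\equiv\int\pa_\pm^2f\,g^2\,dy.
\ee
Next,
\[
\pa_+g\,\pa_-g=\tfrac12\Box(g^2)+g^2-g(mg_{yy}+r).
\]
Multiply by $f$ and integrate. Move $\Box$ onto $f$, and integrate the term
$fmgg_{yy}$ by parts once. This gives
\be\label{null2}
\int f\,\pa_+g\,\pa_-g\,dy\equiv\frac12\int fg^2\,dy.
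\ee

Both $g_t^2$ and $g_y^2$ are linear combinations of $(\pa_+g)^2$, $(\pa_-g)^2$ and
$\pa_+g\,\pa_-g$. By (\ref{null1}) and (\ref{null2}), it remains to treat
$\int\pa^{\le2}f\,g^2\,dy$. Apply part (i) with $f_1=\pa^{\le2}f$ and $f_2=f_3=g$, and
write
\[
(\Box+1)g=\pa_y(mg_y)-\pa_ym\,g_y+r.
\]
After $\pa_y(mg_y)$ is replaced by $mg_y$, all the resulting terms are of the kinds
listed in (ii).
\end{proof}

\end{document}
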